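\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate,geometry}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\len}{length}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bT}{\mathbf T}
\newcommand{\bA}{\mathbf A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Nm}{\mathrm N}
\newtheorem{theorem}{Theorem}[section]
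\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Hilbert's $10^{\text{th}}$ problem and elliptic curves of stable rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
D.~Kundu, A.~Lei and F.~Sprung used auxiliary elliptic curves to treat Hilbert's $10^{\text{th}}$ problem for the rings of integers of $\Q(\sqrt[3]{p},\sqrt{Dq})$, for positive proportions of primes $p$ and $q$. Undecidability is now known for every ring of integers, by way of elliptic curves that keep a positive rank in a given quadratic extension. We construct such curves for every abelian extension of number fields, every Galois extension of odd degree, every extension of degree at most five, and every compositum of quadratic and cubic extensions. The last class contains the fields above for all $p$ and $q$. The common rank is one or two, and it is one if infinitely many primes are inert.
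\end{abstract}

\maketitle

\section{Introduction}

\subsection{Historical Remarks}
The tenth problem on Hilbert's list of 1900 asks for an algorithm that decides whether a polynomial equation has a solution in integers. By the work of M.~Davis, H.~Putnam, J.~Robinson and Y.~Matiyasevich, there is none. J.~Denef and L.~Lipshitz \cite{DL} conjectured that $\Z$ is Diophantine in the ring of integers of every number field, so that the negative answer extends to these rings.

B.~Poonen \cite{Poo} and A.~Shlapentokh \cite{Shl} connected this conjecture with elliptic curves. Given an extension of number fields $L/K$, let us call an elliptic curve $E/K$ \emph{stable in $L$} if
\[
\rank E(K)=\rank E(L)>0 .
\]
Such a curve yields a Diophantine definition of $\cO_K$ in $\cO_L$. The following results on their existence are the closest to ours.
\begin{enumerate}[(a)]
\item B.~Mazur and K.~Rubin \cite{MR10} obtained stable curves of rank one for cyclic extensions of prime degree, assuming a consequence of the finiteness of Shafarevich--Tate groups.
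\item N.~Garc\'ia-Fritz and H.~Pasten \cite{GFP} obtained them for $\Q(\sqrt[3]p,\sqrt{-q})/\Q(\sqrt[3]p)$, with $p$ and $q$ in sets of primes of density $\frac5{16}$ and $\frac1{12}$. D.~Kundu, A.~Lei and F.~Sprung \cite{KLS} raised these densities to $\frac9{16}$ and $\frac7{48}$. They also treated fields $\Q(\sqrt[3]p,\sqrt{Dq})$, where the density of $p$ reaches $\frac{103}{128}$.
\item P.~Koymans and C.~Pagano \cite{KP} constructed stable curves for enough quadratic extensions to prove the Denef--Lipshitz conjecture. L.~Alp\"oge, M.~Bhargava, W.~Ho and A.~Shnidman \cite{ABHS} gave another proof, using abelian varieties.
\end{enumerate}
A negative answer over the field $\Q$ has since been announced in \cite{OAI}. M.~Bhargava and A.~Burungale \cite{BB} show that $\Z$ is Diophantine in every totally real field, and in every number field over which the $abc$ conjecture holds. Thus the undecidability statements of \cite{KLS} have been superseded. For the elliptic curves behind them, the strongest unconditional result that we know for a prescribed extension is due to D.~Zywina \cite{Zyw}.

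\begin{theorem}[Zywina]\label{thm:Zyw}
For every quadratic extension of number fields $L/K$, there are infinitely many elliptic curves $E/K$ with $\rank E(K)=\rank E(L)=1$.
\end{theorem}

\subsection{Our results}
Throughout, ``infinitely many curves'' means infinitely many $j$-invariants. Our first result removes the restrictions on $p$ and $q$ in \cite{KLS}. It also gives stability all the way from $\Q$, and not only from the cubic subfield.

\begin{lthm}\label{thmA}
Let $p$ be a prime, let $d\ne1$ be a square-free integer, and let $L=\Q(\sqrt[3]p,\sqrt d)$. Infinitely many elliptic curves over $\Q$ are stable in $L$. If $d\neq-3$, they can be chosen with $\rank E(\Q)=\rank E(L)=1$.
\end{lthm}

The method works over any base field. The next result contains Theorem~\ref{thm:Zyw}, and makes (a) unconditional for cyclic extensions of every degree.

\begin{lthm}\label{thmB}
Let $L/K$ be any abelian extension of number fields. There are infinitely many elliptic curves $E/K$ with
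\begin{equation}\label{eq:main}
1\le\rank E(K)=\rank E(L)\le2 .
\end{equation}
If $L/K$ is cyclic, they can be chosen of rank one.
\end{lthm}

The upper bound cannot be lowered to $1$ unless the parity conjecture fails. Indeed, every elliptic curve over $\Q$ has root number $+1$ over $\Q(\sqrt{-1},\sqrt{41},\sqrt{73})$; see \cite{DD}.

\begin{lthm}\label{thmC}
There are infinitely many elliptic curves $E/K$ satisfying \eqref{eq:main} in each of the following cases.
\begin{enumerate}[\textup{(}i\textup{)}]
\item $L$ lies in a compositum of quadratic extensions, cubic extensions and odd degree Galois extensions of $K$.
\item $[L:K]\le5$.
\item $[L:K]=n$ is odd and the Galois closure has group $A_n$ or $S_n$.
\item $[L:K]$ is prime and the Galois closure is solvable.
\end{enumerate}
They can be chosen of rank one if infinitely many primes of $K$ are inert in $L$. This always holds in \textup{(iii)} and \textup{(iv)}.
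\end{lthm}

All three results follow from Theorem~\ref{thm:main}. We do not reach the following natural statement.

\begin{problem}
Show that every extension of number fields admits a stable elliptic curve.
\end{problem}

For example, quaternion extensions and sextic extensions with group $S_6$ are not covered. Our descent needs the representations involved to be irreducible modulo $2$, in the weak sense of Definition~\ref{def:adm}.

Several ideas come from earlier work. The family of curves is that of \cite{Zyw}. The plan of combining descent, prepared by auxiliary primes, with additive patterns of primes is that of \cite{KP}. Changing a Selmer group one prime at a time follows \cite{MR10}. The three-term equation is used in \cite{ABHS,Zyw}, and versions over $\Q$ with Chebotarev conditions are in \cite{Kane,FKT}. What we add is a way to control many Artin twists at once, without knowing the residue symbols between the primes that solve the additive equation.

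\subsection*{Organization}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:strategy} explains the strategy and proves its three ingredients. Section~\ref{sec:proof} proves Theorem~\ref{thm:main}. Section~\ref{sec:app} deduces Theorems~\ref{thmA}--\ref{thmC} and returns to the fields of \cite{KLS}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Facts related to Hilbert's $10^{\text{th}}$ Problem}
A subset of a ring is \emph{Diophantine} if it is a projection of the zero set of a polynomial over that ring. If $\Z$ is Diophantine in $\cO_L$, then Hilbert's $10^{\text{th}}$ problem over $\cO_L$ is unsolvable.

\begin{theorem}[Shlapentokh \cite{Shl}]\label{thm:Shl}
If some elliptic curve over $K$ is stable in $L$, then $\cO_K$ is Diophantine in $\cO_L$.
\end{theorem}

\subsection{Facts about Selmer groups}
Let $k$ be a finite field of characteristic $2$, and let $N$ be a finite $k[G_K]$-module with dual $N^\vee$. Write $h^0$ for $\dim_kH^0$. A \emph{Selmer structure} is a family of subspaces $\cL_v\subset H^1(K_v,N)$, almost all equal to the unramified subspace. It defines $\Sel_\cL\subset H^1(K,N)$. The annihilators $\cL_v^\perp$ under the Tate pairing define $\Sel_\cL^\perp\subset H^1(K,N^\vee)$. The Greenberg--Wiles formula \cite[Theorem~8.7.9]{NSW} says that
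\begin{equation}\label{eq:GW}
\dim\Sel_\cL-\dim\Sel^\perp_\cL=h^0(K,N)-h^0(K,N^\vee)+\sum_ve_v,\qquad e_v:=\dim\cL_v-h^0(K_v,N).
\end{equation}
By \emph{global duality} we mean the following statement \cite[Theorem~2.3.4]{MR04}: if $\cL\subset\cL'$, then the image of $\Sel_{\cL'}$ in $\bigoplus_v\cL'_v/\cL_v$ is the annihilator of $\Sel_\cL^\perp$.

We call $v$ \emph{odd} if it is finite and does not divide $2$. At such a place we fix a uniformizer $\pi$, a Frobenius element $\sigma$ and a generator $\tau$ of tame inertia. If $N$ is unramified at $v$, the \emph{residue} of a class $c$ is $\res_vc=c(\tau)$. The pairing of $c$ with an unramified class $c'$ is then $\langle \res_vc,c'(\sigma)\rangle$. We identify $K^\times/K^{\times2}$ with $H^1(K,\F_2)$. The symbol $[\,\cdot\,]$ is $1$ if the condition inside holds and $0$ otherwise.

\subsection{Facts about Galois representations}
Let $G_0$ be the Galois group of the Galois closure of $L/K$. Let $\cI$ be the set of irreducible constituents, over $\overline\Q_2$, of the permutation representation on the $K$-embeddings of $L$. It contains the trivial representation $\mathbf 1$ and is closed under duality.

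Let $J$ be a normal elementary abelian $2$-subgroup of $G_0$, possibly trivial. By Clifford theory each $\rho\in\cI$ has the form $\Ind_H^{G_0}\rho_0$. Here $\rho_0$ is the isotypic part of $\rho$ for a character of $J$, and $H$ is the stabilizer of that character.

\begin{definition}\label{def:adm}
The extension $L/K$ is \emph{admissible} if, for some $J$, every $\rho\in\cI$ satisfies:
\begin{enumerate}[(i)]
\item its character takes values in $\Q(\mu_m)$ for an odd $m$;
\item the reduction $N_0$ of $\rho_0$ modulo $2$ is irreducible;
\item $H^1(\overline H,N_0)=0$, where $\overline H$ is the image of $H$ in $\mathrm{GL}(N_0)$.
\end{enumerate}
\end{definition}

From now on $L/K$ is either admissible, or abelian with $J=1$. Let $F$ be obtained from the Galois closure by adjoining $\sqrt2$. Put $G=\Gal(F/K)$, and let $\varepsilon\colon G\to\{\pm1\}$ be the character of $\sqrt2$. Since $G$ is $G_0$ or $G_0\times\Z/2$, we may regard $J$ as a normal subgroup of $G$.

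For $\rho\in\cI$, let $O$ be the ring of integers of the field generated over $\Q_2$ by its character. Let $\varpi$ be a uniformizer and $k$ the residue field. As $\rho_0$ is irreducible modulo $2$, it has a model $\Lambda_0$ over $O$ \cite[IV.9.3]{Feit}, unique up to scaling. Put
\[
\Lambda=\Ind\Lambda_0,\qquad N=\Lambda/\varpi\Lambda,\qquad n=\dim_kN .
\]
The lattice attached to $\rho^\vee$ is the dual of $\Lambda$. Choices that depend on $\rho$ will be made for one member of each $\Gal(\overline\Q_2/\Q_2)$-orbit and transported to the others.

We say that $\rho$ is of the \emph{first kind} if $O$ is unramified, and then put $\kappa=1$. Otherwise $\rho$ is of the \emph{second kind}, and we put $\kappa=1+i\in O$. The second kind occurs only in the abelian case, for characters $\chi$ of order divisible by $4$.

For $g\in G$ and $\eta=\pm1$, let $U_g^\eta\subset N$ be the image of $\{\lambda\in\Lambda: g\lambda=\eta\lambda\}$. Let $W_g^\eta$ be the quotient of $N$ by the image of $\Lambda\cap(g-\eta)\Lambda[1/2]$. Both have dimension $\dim\rho^{g=\eta}$. We omit the superscript when $\eta=\varepsilon(g)$.

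\begin{lemma}\label{lem:rep}\leavevmode
\begin{enumerate}[\textup{(}a\textup{)}]
\item A class in $H^1(G,N)$ that is trivial on every cyclic subgroup is zero.
\item If $\rho\ne\mathbf1$ and $0\ne x\in N^G$, then $x$ has non-zero image in $W_g^{-}$ for some $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Shapiro's lemma reduces us to a class with values in $N_0$. It is trivial on the kernel of the action, so it comes from $H^1(\overline H,N_0)$. This group vanishes by (iii), or in the abelian case because $\overline H$ has odd order.

(b) Here $N_0$ is trivial, so $\rho_0$ is a character of $2$-power order. It is non-trivial because $\rho\neq\mathbf 1$. Take $g$ with $\rho_0(g)=-1$. The projection $N\to N_0$ factors through $W_g^-$ and does not kill $x$.
\end{proof}

\section{Strategy}\label{sec:strategy}

A \emph{triple} is an element $t=(A,B,C)$ with non-zero entries and $A=B+C$. It defines the curve
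\[
E=E_t\colon\ y^2=x^3+2ACx^2+ABC^2x,\qquad \Delta=64A^3B^2C^7,\qquad j=\frac{64(B+4C)^3}{B^2C},
\]
with the points $(0,0)$ and $P=(-AC,AC^2)$. This is the family of \cite{Zyw} in other coordinates. Scaling $t$ does not change $E$.

\begin{theorem}\label{thm:main}
Let $L/K$ be abelian or admissible. Then infinitely many curves $E_t/K$ satisfy \eqref{eq:main}. If infinitely many primes of $K$ are inert in $L$, they can be chosen of rank one.
\end{theorem}

Let $E'=E/\langle(0,0)\rangle$ and $T=T_2E$. Let $T'\subset T$ be the preimage of $\langle(0,0)\rangle$, which we identify with $T_2E'$. Put
\[
b=AB,\qquad b'=AC,\qquad z=-AC .
\]
Recall the classical descent by a $2$-isogeny. The images of $E(K_v)$ in $H^1(K_v,T/T')$ and of $E'(K_v)$ in $H^1(K_v,T'/2T)$ are exact annihilators. The first contains the classes $b$ and $z$ of $(0,0)$ and $P$. The second contains $b'$.

Choose a basis $e_1,e_2$ of $T$ with $T'=\langle2e_1,e_2\rangle$, and put $f_1=\kappa e_1$, $f_2=e_2$. For $\rho\in\cI$ consider the Galois-stable lattices
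\[
\bT=\kappa T\otimes\Lambda+T'\otimes\Lambda=\Lambda f_1\oplus\Lambda f_2,\qquad
\bT_1=\varpi\Lambda f_1\oplus\Lambda f_2 .
\]
Both $\bT/\bT_1$ and $\bT_1/\varpi\bT$ are isomorphic to $N$. If $\kappa\neq1$, then $\bT/\varpi\bT=Nf_1\oplus Nf_2$ as Galois modules. The Weil pairing, divided by $\kappa$, puts the lattices $\bT$ for $\rho$ and $\rho^\vee$ in perfect duality. The Bloch--Kato subgroups $H^1_f(K_v,\bT)$ are orthogonal under it. They equal $H^1(K_v,\bT)$ for $v\nmid2$.

Let $\cL_v$ be the image of $H^1_f(K_v,\bT)$ in $H^1(K_v,\bT/\bT_1)=H^1(K_v,N)$. This Selmer structure defines groups $\Sel_\rho$ and $\Sel_\rho^\perp$, and integers $e_v$. Let $I_\rho\subset\Sel_\rho$ be the image of $H^1_f(K,\bT)$.

\begin{lemma}\label{lem:rank}
The multiplicity of $\rho^\vee$ in $E(F)\otimes\overline\Q_2$ is at most
\[
\dim I_\rho+\dim\Sel^\perp_{\rho^\vee}-2h^0(K,N).
\]
\end{lemma}

\begin{proof}
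The multiplicity is at most the rank of $H^1_f(K,\bT)$. This rank is the length of the cokernel minus the length of the kernel of the composite
\[
H^1_f(K,\varpi\bT)\to H^1_f(K,\bT_1)\to H^1_f(K,\bT).
\]
Each arrow has kernel $H^0(K,N)$. The second has cokernel $I_\rho$. The cokernel of the first embeds in $H^1(K,\bT_1/\varpi\bT)$, and by orthogonality it lies in $\Sel^\perp_{\rho^\vee}$.
\end{proof}

We want this bound to be zero for every $\rho\ne\mathbf1$. We first find a curve that has, outside a prescribed set, just six bad primes. We then add auxiliary primes and find a second curve, whose six new primes imitate the old ones. There are three ingredients:
\begin{enumerate}
\item a description of the local conditions;
\item a theorem producing triples with prescribed Frobenius elements;
\item a way to make auxiliary primes act independently on the different $\rho$.
\end{enumerate}

\subsection{Step 1: The local conditions}
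Put $\bA=\bT[1/2]/\bT$ and $\bA_1=\bT[1/2]/\bT_1$. For odd $v$, the group $H^1(K_v,\bT)=H^0(K_v,\bA)$ is finite, and
\begin{equation}\label{eq:length}
e_v=\len H^0(K_v,\bA)-\len H^0(K_v,\bA_1).
\end{equation}
Finiteness shows that $\cL_v$ is determined by $E[2^m]$ and $(0,0)$ for one large $m$. Hence it is locally constant in $t$. If $E$ has good reduction at $v$ and $v$ is unramified in $F$, then $\cL_v$ is the unramified subspace.

Let $v$ be odd and unramified in $F$, with Frobenius $g\in G$. Suppose that one of $A,B,C$ has positive valuation and the other two are units. We call $v$
\begin{itemize}
\item an \emph{$A$-prime} if $v(A)=1$;
\item a \emph{$B$-prime} if $v(B)$ is a positive multiple of $4|G|$;
\item a \emph{$C$-prime of sign $\eta$} if $v(C)$ is a positive multiple of $4|G|$, where $\eta=+1$ if and only if $z$ is a square in $K_v$.
\end{itemize}
Each of these possibilities occurs for some triple over $K_v$. The class $b'$ is a square at a $B$-prime, and $b$ is a square at a $C$-prime.

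\begin{lemma}\label{lem:BC}
At a $B$-prime, $\cL_v=\{c:\res_vc\in U_g\}$ and $e_v=\dim\rho^{g=\varepsilon(g)}$. At a $C$-prime of sign $\eta$, the space $\cL_v$ consists of the unramified classes $c$ for which $c(\sigma)$ vanishes in $W^\eta_g$, and $e_v=-\dim\rho^{g=\eta}$. In both cases, if $\kappa\ne1$, the image of $H^1(K_v,\bT)$ in $H^1(K_v,\bT/\varpi\bT)$ contains $\cL_vf_1$.
\end{lemma}

\begin{proof}
At a $B$-prime the reduction is $y^2=x^2(x+2A^2)$, and we put $\eta=\varepsilon(g)$. At a $C$-prime we remove a square from $C$, and the reduction is $y^2=x(x+AC)^2$. In both cases the reduction is multiplicative, and it is split if and only if $\eta=1$.

Tate's uniformization gives a submodule $\bT^+\subset\bT$ with quotient $\bT^-$, both copies of $\Lambda$. Frobenius acts on them by $(\Nm v)\eta g$ and $\eta g$. The map $\tau-1\colon\bT^-\to\bT^+$ is multiplication by a non-zero scalar $\mu$ divisible by $4|G|$.

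A cocycle is a pair $c(\tau),c(\sigma)$ compatible with $\sigma\tau\sigma^{-1}=\tau^{\Nm v}$. This relation forces $c(\tau)\in\bT^+$, and then reads
\[
(\eta g-1)\,c(\tau)=\mu\,\overline{c(\sigma)},
\]
where the bar denotes the image in $\bT^-$. Average over the powers of $\eta g$, whose order divides $2|G|$. We find that, modulo $\varpi$, the solutions are exactly the pairs with $c(\tau)\in U^\eta_g$ and with $\overline{c(\sigma)}$ vanishing in $W_g^\eta$.

At a $B$-prime the point $(0,0)$ reduces to the node, so $\bT^+/\varpi$ maps isomorphically to $\bT/\bT_1$. At a $C$-prime it does not, so $\bT^+\subset\bT_1$. This gives $\cL_v$. If $\kappa\ne1$, then $\bT^+/\varpi$ is $Nf_1$ or $Nf_2$ respectively. The conditions on the two components are then independent, which proves the last assertion.
\end{proof}

\begin{lemma}\label{lem:A}
Let $v$ be an $A$-prime. If $\rho$ is of the first kind, then
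\[
\cL_v=b\cup N^g,\qquad \cL_v^\perp=b'\cup(N^\vee)^g,\qquad e_v=0.
\]
If $\rho=\chi$ is of the second kind, then $e_v=[\chi(g)^2=-1]$. More precisely, $H^1(K_v,N)=0$ unless $\chi(g)$ has $2$-power order. In that case let $u\in H^1(K_v,\F_2)$ be the non-zero unramified class.
\begin{enumerate}[\textup{(}a\textup{)}]
\item If $\chi(g)=\pm1$, then $\cL_v=kb$ and $\cL_v^\perp=kb'$.
\item If $\chi(g)$ has order at least $8$, then $\cL_v=ku$.
\item If $\chi(g)=\pm i$, then $\cL_v=H^1(K_v,N)$, and the image of $H^1(K_v,\bT)$ modulo $\varpi$ is
\[
\{(x_1u+x_2b)f_1+(x_2u+x_1b')f_2:\ x_1,x_2\in k\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The reduction has type III, so $\tau^2=-1$ on $T$. It follows that $(\tau-1)T=T'$ and $(\tau-1)T'=2T$. Since $b'$ equals $-b$ up to squares, the classes $b$ and $b'$ are orthogonal.

For the first kind, $H^0(K_v,\bA)=(0,0)\otimes N^g$, and its image is $b\cup N^g$. Counting dimensions gives $\cL_v^\perp$.

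For the second kind, $(\tau-1)\bT=\kappa\bT$, so the inertia invariants of $\bA$ are $\kappa^{-1}\bT/\bT$. The fields $K(E[2])$ and $K(E'[2])$ are $K(\sqrt{b'})$ and $K(\sqrt b)$. Hence each $\gamma\in G_{K_v}$ satisfies
\[
\gamma f_1\equiv\chi(\gamma)\bigl(f_1+\kappa b'(\gamma)f_2\bigr),\qquad
\gamma f_2\equiv\chi(\gamma)\bigl(f_2+\kappa b(\gamma)f_1\bigr)\pmod{\varpi\kappa\bT}.
\]
If $\chi(g)^4=1$, all of $\kappa^{-1}\bT/\bT$ is invariant. The coboundary of $\kappa^{-1}(x_1f_1+x_2f_2)$ is then the class displayed in (c), with $u$ replaced by $0$ when $\chi(g)=\pm1$. In case (b) the invariants are $(\chi(g)-1)^{-1}\bT/\bT$, and their coboundaries reduce to the unramified classes.
\end{proof}

\begin{lemma}\label{lem:last}
Let $v$ be odd and split completely in $F$. Suppose that one of $A,B,C$ has valuation one and the others are units. If $v(B)=1$, then $\cL_v=H^1(K_v,N)$ and $e_v=n$. Otherwise $\cL_v=z\cup N$, so $e_v=0$ and $\cL_v$ contains no non-zero unramified class.
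\end{lemma}

\begin{proof}
Use $\kappa T\otimes\Lambda\subset\bT$, and $T'\otimes\Lambda\subset\bT_1$ for $\rho^\vee$. We see that $\cL_v$ contains the image of $E(K_v)$ tensored with $N$, and that $\cL_v^\perp$ contains the image of $E'(K_v)$ tensored with $N^\vee$. Both inclusions are therefore equalities. If $v(B)=1$, then $E$ is a Tate curve and the image of $E(K_v)$ is everything. Otherwise $z$ and $b'$ are non-trivial and ramified, so this image is generated by $z$.
\end{proof}

At the remaining places we need only the numbers $e_v$. Write $\rec_v$ for the local reciprocity map, normalized to send uniformizers to Frobenius elements.

\begin{lemma}\label{lem:bad}
For each triple $t_v$ below, $\cL_v$ is constant near $t_v$ and $e_v$ is as stated.
\begin{enumerate}[\textup{(}a\textup{)}]
\item Let $v$ be archimedean and $t_v=(2,1,1)$. Then $e_v=-n$ if $v$ is complex. If $v$ is real with complex conjugation $g$, then $e_v=-\dim\rho^{g=-1}$.
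\item Let $v\mid2$. There is $t_v=(1+s,s,1)$, with $s$ and $1+s$ squares, for which $e_v=0$.
\item Let $v$ be odd and $t_v=(2,1,1)$. Then $e_v=0$ for $\rho$ of the first kind.
\item Let $v$ be odd, $G$ abelian and $\rho=\chi$. If $\Nm v\equiv1\pmod4$ and $t_v=(\pi^4,1,\pi^4-1)$, then $e_v=0$. If $\Nm v\equiv3\pmod4$ and $t_v=(\pi,1,\pi-1)$, then
\[
e_v=[\chi|_{G_{K_v}}\text{ has $2$-power order}]\cdot[\chi(g_v)^2=-1],\qquad g_v=\rec_v(A/C).
\]
\item Let $v$ be odd and unramified in $F$, with Frobenius $g$. Put $\ell_m=\len(\Lambda/m\Lambda)^g$. For $\rho$ of the first kind, the triples
\[
(1+\pi,\pi,1),\qquad(1,1-\pi,\pi),\qquad(1,1+\pi^2,-\pi^2)
\]
give $e_v=\ell_2$, $\ell_4-2\ell_2$ and $\ell_2-\ell_4$ respectively. For $\chi$ of the second kind, the first triple gives $e_v=[\chi(g)^4=1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The complex case is clear. At a real place, $E[2]$ is real and $(0,0)$ lies on the identity component. So $\bT=\bT^+\oplus\bT^-$, where $N=\bT^-/\varpi$ and $\bT^-$ is $\Lambda$ twisted by the sign. The image of $H^1(K_v,\bT^-)$ has dimension $h^0(K_v,N)-\rank H^0(K_v,\bT^-)$.

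(b) Put $\alpha=(1+\sqrt{-7})/2\in\Z_2$. The equation $j=-3375$ in $s=B/C$ is
\[
(s+64)(64s^2+47s+64)=0.
\]
Its irrational roots are $(\alpha/\bar\alpha)^{\pm6}$. They correspond to the kernels of the complex multiplications $\alpha$ and $\bar\alpha$. For both roots $s$ and $1+s$ are squares, because $\alpha^6+\bar\alpha^6=9$. The curve is a quadratic twist of one with good ordinary reduction. We take the root for which $(0,0)$ lies in the formal group of the latter.

Near $t_v$, the ordinary filtration $0\to\bT^+\to\bT\to\bT^-\to0$ has constant graded pieces, and $N=\bT^-/\varpi$. The group $H^1_f(K_v,\bT)$ consists of the classes with torsion image in $H^1(K_v,\bT^-)$; see \cite[\S2]{Gre}. At $t_v$ the filtration splits, by complex multiplication. Near $t_v$ it therefore splits modulo a power of $2$ that kills the finite group $H^2(K_v,\bT^+)$. Hence $H^1(K_v,\bT)\to H^1(K_v,\bT^-)$ is onto. So $\cL_v$ is the image of $H^1(K_v,\bT^-)_{\rm tors}$, which has dimension $h^0(K_v,N)$.

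(c) The curve $y^2=x^3+4x^2+2x$ has good reduction, and $E'$ is its twist by $-2$. By \eqref{eq:length} it suffices to show that $T\cong T'$ over $K_v$. This is clear if $-2$ is a square. Otherwise $\sigma$ has trace zero on $T$. The lattice $T$ is free of rank one over an order in $\Q_2[\sigma]$. The automorphism $\sigma\mapsto-\sigma$ preserves every order, so $T$ is isomorphic to its unramified quadratic twist.

(d) We may assume that $\chi|_{G_{K_v}}$ has $2$-power order, since otherwise $N$ has no local cohomology. In the first case $E$ has good reduction, so we may also assume that $\chi$ is ramified. The inertia invariants of $\bA$ and $\bA_1$ are then killed by $2$. As $b$ and $b'$ are squares, Galois acts trivially on $T/2T$ and $T'/2T'$. Hence it acts on $\bT/2\bT$ and $\bT_1/2\bT_1$ through $\chi$, and the two lengths in \eqref{eq:length} agree.

In the second case $\chi$ is at most quadratic on inertia. The computation of Lemma~\ref{lem:A} applies, with $\tau$ possibly replaced by $-\tau$.

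(e) The divisible parts of the inertia invariants contribute equally to both terms of \eqref{eq:length}. So we compare the Frobenius invariants of the finite quotients. For the first kind these quotients are the component groups of $E$ and $E'$, tensored with $\Lambda$. The Kodaira types are $(\mathrm I_2,\mathrm I_1)$, $(\mathrm I_1^*,\mathrm I_2^*)$ and $(\mathrm I_2,\mathrm I_4)$, with all components rational; see \cite[proof of Lemma~2.2]{Zyw}. The groups are thus $(\Z/2,0)$, $(\Z/4,(\Z/2)^2)$ and $(\Z/2,\Z/4)$. For the second kind the quotients are $O/2\kappa^{-1}$ and $O/2\kappa^{-1}\varpi^{-1}$, with Frobenius acting by $\pm\chi(g)$.
\end{proof}

\subsection{Step 2: Triples with prescribed Frobenius elements}
We let each entry be a product of two primes, which makes the minor arcs elementary.

\begin{proposition}\label{prop:circle}
Let $M/K$ be finite Galois with group $\Gamma$. Let $S$ be a finite set of places containing those that are archimedean, above $2$, or ramified in $M$. For $v\in S$ let $t_v=(A_v,B_v,C_v)$ be a triple over $K_v$. For $X\in\{A,B,C\}$ let $\sigma_X,\sigma_X'\in\Gamma$ satisfy
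\begin{equation}\label{eq:rec}
\sigma_X\sigma'_X\prod_{v\in S}\rec_v(X_v)=1\quad\text{in }\Gamma^{\rm ab}.
\end{equation}
Then there are triples $t=(A,B,C)$ over $K$ with the following properties.
\begin{enumerate}[\textup{(}1\textup{)}]
\item $t$ is arbitrarily close to $t_v$ at the finite places of $S$, and a positive multiple of $t$ is arbitrarily close to $(t_v)_{v\mid\infty}$.
\item Outside $S$, each $X$ generates a product $\fp_X\fp_X'$ of primes with Frobenius classes $\sigma_X,\sigma'_X$. The six primes are distinct and have arbitrarily large norm.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\fm$ be a high power of the product of the finite places of $S$. Adjoin to $M$ the narrow ray class field modulo $\fm$, and lift the $\sigma_X,\sigma'_X$ so that \eqref{eq:rec} still holds. Now $\Gamma^{\rm ab}$ is that ray class group. Put $r=[K:\Q]$ and $K_\infty=K\otimes\mathbb R$.

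Fix $X$, and primes $\fa,\fa'\notin S$ with Frobenius classes $\sigma_X,\sigma_X'$. By \eqref{eq:rec} there is $X_0\in K^\times$ that generates $\fa\fa'$ outside $S$, with $X_0/X_v$ congruent to $1$ modulo $\fm$ at finite $v\in S$ and positive at real $v$. Put $\lambda(x)=\log\Nm(x\fa)$ if $x\in1+\fm\fa^{-1}$ is totally positive and $x\fa$ is a prime with Frobenius class $\sigma_X$. Put $\lambda(x)=0$ otherwise. Define $\lambda'$ in the same way from $\fa'$ and $\sigma_X'$. We look for $X$ in the form $X_0xx'$.

\emph{Distribution of $\lambda$.} We use the Siegel--Walfisz theorem for Hecke characters; see \cite{Mit,Gol} and \cite[\S5.10]{IK}. Over a fixed number field, let $\psi$ be a unitary Hecke character, not of the form $|\cdot|^{i\theta}$, with conductor and archimedean parameters bounded by a fixed power of $\log Y$. Then
\[
\sum_{\Nm\fp\le Y}\psi(\fp)\log\Nm\fp\ll_m Y(\log Y)^{-m}\quad\text{for every }m.
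\]
For $\psi=|\cdot|^{i\theta}$, the prime ideal theorem gives a main term with the same error.

Let $R$ be large and $\fm\mid\fq$, with $\Nm\fq\le(\log R)^{O(1)}$. Let $\xi$ be an invertible class in $\fa^{-1}/\fq\fa^{-1}$ congruent to $1$ modulo $\fm$. Let $f$ be smooth and supported in a fixed compact set of totally positive elements of $K_\infty^\times$, with each derivative bounded by a power of $\log R$. Then
\begin{equation}\label{eq:SW}
\sum_{x\in\xi}\lambda(x)f(x/R)=\frac{c\,R^r}{\varphi(\fq)}\int f+O_m\bigl(R^r(\log R)^{-m}\bigr),
\end{equation}
where $c>0$ is independent of $\fq$, $\xi$ and $f$.

To see this, sum $f(x/R)$ over the generators $x\in\xi$ of $\fp\fa^{-1}$. The result is the value at $\fp$ of a smooth function on the id\`ele class group, which we expand in Hecke characters modulo $\fq$. Characters with parameters beyond a large power of $\log R$ are negligible. The indicator function of the class of $\sigma_X$ is a combination of characters induced from $\langle\sigma_X\rangle$. We thus obtain sums of the above type over the fixed field of $\sigma_X$. Main terms arise only from characters of $\Gamma^{\rm ab}$ multiplied by $|\cdot|^{i\theta}$. All characters of $\Gamma^{\rm ab}$ contribute equally, since $\sigma_X$ maps to the ray class of $\fa$. This gives \eqref{eq:SW}.

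\emph{The circle method.} Choose non-negative smooth bump functions $w,w'$ concentrated at $(X_v)_{v\mid\infty}/X_0$ and at $1$. Let $\fb$ be a fractional ideal supported on $S$ and containing all three ideals $X_0(\fa\fa')^{-1}$. Let $\fb^*$ be its dual under the trace. For $\alpha\in K_\infty/\fb^*$ put
\[
S_X(\alpha)=\sum_{x,x'}\lambda(x)\lambda'(x')\,w(x/R)\,w'(x'/R)\,e^{2\pi i\Tr(\alpha X_0xx')}.
\]
The weighted number of solutions of $A=B+C$ is $\int S_A(-\alpha)S_B(\alpha)S_C(\alpha)\,d\alpha$. An element has $O(1)$ representations $X_0xx'$ in this sum. So $\int|S_X|^2\ll R^{2r}(\log R)^2$.

Let $Q$ be a large fixed power of $\log R$. Call $\alpha$ \emph{major} if $\alpha=\gamma+\beta$, where $\gamma$ has order at most $Q$ and $|\beta|\le QR^{-2}$. We claim that $|S_X(\alpha)|\ge R^{2r}(\log R)^{-3}$ forces $\alpha$ to be major.

Fix bases $(\omega_i)$ of $\fa^{-1}$ and $(\omega'_j)$ of $\fa'^{-1}$. Apply Cauchy--Schwarz in $x'$ and sum the geometric series. For a proportion $(\log R)^{-O(1)}$ of the $h\in\fa^{-1}$ of size $O(R)$, we get
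\[
\|\Tr(\alpha X_0h\omega_j')\|\le(\log R)^{O(1)}R^{-1}\quad\text{for all }j.
\]
The same proportion occurs on some line in each direction $\omega_i$. Vinogradov's lemma \cite[Lemma~3.2]{GT} then gives a positive integer $q\le(\log R)^{O(1)}$ with
\[
\|q\Tr(\alpha X_0\omega_i\omega_j')\|\le(\log R)^{O(1)}R^{-2}\quad\text{for all }i,j.
\]
The $X_0\omega_i\omega'_j$ span a sublattice of finite index in $\fb$, so the claim follows. The minor arcs therefore contribute $O(R^{4r}/\log R)$.

On the major arcs, two applications of \eqref{eq:SW} give
\[
S_X(\gamma+\beta)=c_XR^{2r}\,\widehat\mu_X(\gamma)\,\widehat w_X(R^2\beta)+O_m\bigl(R^{2r}(\log R)^{-m}\bigr),\qquad c_X>0.
\]
Here $w_X$ is a smooth bump function at $(X_v)_{v\mid\infty}$. The measure $\mu_X$ is the uniform probability measure on
\[
\prod_{v\in S,\ v\nmid\infty}X_v(1+\fm\cO_v)\times\prod_{v\notin S}\cO_v^\times.
\]
So the major arcs contribute $(c'+o(1))R^{4r}$. The constant $c'$ is a positive multiple of the product of
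\[
\iint w_A(y+y')w_B(y)w_C(y')\,dy\,dy'\quad\text{and}\quad\sum_\gamma\widehat\mu_A(-\gamma)\widehat\mu_B(\gamma)\widehat\mu_C(\gamma).
\]
The integral is positive because $A_v=B_v+C_v$. The sum is an absolutely convergent Euler product. Its factor at $v\in S$ is positive for the same reason. Its factor at $v\notin S$ is $1-(\Nm v-1)^{-2}$, which is positive as $v$ is odd. Hence $c'>0$.

Finally, if two of the six primes coincide, then either $\fp_X=\fp'_X$ for some $X$, or one prime divides all of $A,B,C$. These solutions contribute $O(R^{3r}(\log R)^6)$.
\end{proof}

\subsection{Step 3: Separating the representations}
A \emph{circuit} of size $a'\times a$ consists of elements $g_1,\dots,g_l\in G$ and a block matrix
\[
\begin{pmatrix}X_{11}&X_{12}\\X_{21}&X_{22}\end{pmatrix}
\]
over $\F_2[G]$ of size $(a'+l)\times(a+l)$. We require that, for every $\rho\in\cI$, the block $X_{22}$ induce an isomorphism $\overline X_{22}\colon\bigoplus_jU_{g_j}\to\bigoplus_jW_{g_j}$. The \emph{value} of the circuit is the family of maps
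\[
Z_\rho=X_{11}+X_{12}\,\overline X_{22}^{\,-1}X_{21}\colon N^a\to N^{a'},
\]
where the inclusions of the $U_{g_j}$ and the projections to the $W_{g_j}$ are understood. This is a variant of the usual representation of non-commutative rational functions by Schur complements; compare \cite{Cohn}.

\begin{proposition}\label{prop:circuit}
Choose a $k$-linear map $Z_\rho\colon N^a\to N^{a'}$ for one $\rho$ in each $\Gal(\overline\Q_2/\Q_2)$-orbit in $\cI$. Then some circuit has these maps as its value.
\end{proposition}

\begin{proof}
Concatenating circuits shows that sums and block matrices of values are values. By block elimination, we obtain no new values if we allow the matrix of a circuit to be itself a value. Products are values too: take all $g_j=1$, $X_{11}=0$ and $X_{22}=1$. So the values of size $1\times1$ form an $\F_2$-algebra $\cR\subset\prod\End_k(N)$ containing the image of $G$. We must show that $\cR$ is the whole product.

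Each $N\otimes_{\F_2}\overline\F_2$ is a direct sum indexed by the embeddings of $k$. Taken together, these summands correspond to the orbits in $\cI$ of the inertia group of $\overline\Q_2/\Q_2$. We show that they are simple and pairwise non-isomorphic over $\cR\otimes\overline\F_2$. The density theorem and a count of dimensions then finish the proof.

An element $g\in J$ acts on $\Lambda$ diagonally, by signs. The circuit with $g_1=g$ and matrix $\left(\begin{smallmatrix}0&1\\1&1\end{smallmatrix}\right)$ has as its value the projection onto an eigenspace of $g$. Thus $\cR$ contains the projections of $N$ onto the conjugates of $N_0$. Since $N_0$ is absolutely irreducible, every summand is simple.

Now let $g\in G$ be arbitrary. On each summand, the elements of $\cR\otimes\overline\F_2$ that induce an isomorphism $U_g\to W_g$ form a non-empty Zariski open set. Choose an element in all these sets. It lies in $\cR\otimes\F_{2^l}\subset M_l(\cR)$ for some $l$. Use it as $X_{22}$, with $g_1=\dots=g_l=g$, $X_{11}=0$ and $X_{12}=X_{21}=1$. The value is an element of $M_l(\cR)$ with image $U_g^l$. Consequently an $\cR$-isomorphism between two summands preserves every $U_g$.

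Let $g$ have $2$-power order, and let $h$ be an element of odd order commuting with $g$. Two isomorphic summands give the same Brauer character of $\langle h\rangle$ on $U_g$. So their characters $\chi_1,\chi_2$ have the same average
\[
\frac1{|\langle g\rangle|}\sum_{g'\in\langle g\rangle}(\varepsilon\chi_i)(hg').
\]
Comparing $g$ with $g^2$, we get the same average over the generators $g'$ of $\langle g\rangle$. This is the value at $hg$ of the average of the inertia conjugates of $\varepsilon\chi_i$. Every element of $G$ has the form $hg$. By linear independence of characters, $\chi_1$ and $\chi_2$ lie in the same inertia orbit.
\end{proof}

\section{Rank stabilization in abelian and admissible extensions}\label{sec:proof}

We now prove Theorem~\ref{thm:main}. Every new prime is chosen, by the Chebotarev density theorem, to be odd, unramified in $F$, and different from all earlier ones. When we prescribe its Frobenius, we fix a place above it that realizes the given element.

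\subsection{A first curve}
We choose a finite set of places $\Sigma$, and a triple $t_v$ at each. Start with the places that are archimedean, above $2$, or ramified in $F$. Use the triples of Lemma~\ref{lem:bad}(a) and (b), and those of (c) in the admissible case or (d) in the abelian case.

For each $g\in G$, add the following primes with Frobenius $g$: two $A$-primes, a $B$-prime $q_g$, and a $C$-prime of each sign. Write $r_g$ for the $C$-prime of sign $\varepsilon(g)$.

Put $\Theta_X=\prod_{v\in\Sigma}\rec_v(X_v)\in G^{\rm ab}$. The $B$-primes and $C$-primes do not contribute to it. We add primes to make $\Theta_A=\Theta_B=\Theta_C$.

\emph{Admissible case.} By Lemma~\ref{lem:bad}(b), $\Theta_B/\Theta_C=h^2$ for some $h\in G$. Add three primes with Frobenius $h$, carrying the three triples of Lemma~\ref{lem:bad}(e). They multiply $\Theta_B/\Theta_C$ by $h^{-2}$, and their terms $e_v$ have sum zero. One more $A$-prime makes $\Theta_A=\Theta_C$.

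\emph{Abelian case.} At every place so far, $B/C$ is a square, or $-1$ times a square, or has trivial image under $\rec_v$. So $\Theta_B/\Theta_C=h_0h^2$ with $h_0^2=1$. Add three primes with the triple $(1+\pi,\pi,1)$ and Frobenius elements $h_0,h^{-1},h^{-1}$. For each ramified odd place $v$ with $\Nm v\equiv3\pmod4$, add an $A$-prime with Frobenius $g_v$. Now $\Theta_A/\Theta_C$ is a square, and we cancel it by two $A$-primes with the same Frobenius.

In either case, one more prime, with the triple $(2\pi,\pi,\pi)$ of good reduction, makes every $\Theta_X$ trivial.

Let $\mathcal S$ be the group of functions on $\cI$ generated by the functions $\rho\mapsto\dim\rho^{g=1}$. It contains $\dim\rho^{g=-1}=\dim\rho^{g^2=1}-\dim\rho^{g=1}$. Consider
\[
e(\rho)=2n+\sum_{v\in\Sigma}e_v .
\]
In the admissible case, Lemmas~\ref{lem:BC}, \ref{lem:A} and~\ref{lem:bad} show that $e\in\mathcal S$.

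In the abelian case, write $e=e_0+e_1$. Here $e_1(\chi)$ collects the terms from the $A$-primes and from Lemma~\ref{lem:bad}(d). It also collects $e_v-[\chi(g)^2=1]$ for each of the three primes with $v(B)=1$, where $g$ is its Frobenius. Then $e_0\in\mathcal S$. By the same lemmas, $e_1(\chi)$ depends only on $\ker\chi$, and vanishes if $\chi$ is of the first kind. It is even if $\chi$ has $2$-power order: the term for $h_0$ is zero, and the others come in equal pairs.

We can now change $e$ by any element of $\mathcal S$, without changing the $\Theta_X$. A $C$-prime of sign $+$ with Frobenius $g$ subtracts $\dim\rho^{g=1}$. A $B$-prime with Frobenius $g^2$, together with a $C$-prime of sign $-$ with Frobenius $g$, adds it. So we may arrange that $e=0$ in the admissible case, and $e_0=0$ in the abelian case.

If infinitely many primes are inert, then some $g$ permutes the embeddings of $L$ in one cycle, and $\dim\rho^{g=1}=[\rho=\mathbf1]$. In that case we add this function as well, so that $e(\mathbf1)=1$.

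Finally, in the abelian case, add for each $g$ a set $\Sigma_g$ of $\nu$ further $A$-primes with Frobenius $g$. Here $\nu$ is a large multiple of $2|G|$, so the $\Theta_X$ do not change. For $\chi$ of the second kind, let $m_\chi\geq1$ be the number of $g$ with $\chi(g)=\pm i$. Let $\Sigma_\chi$ be the union of the corresponding sets $\Sigma_g$. Then
\begin{equation}\label{eq:echi}
e(\chi)=e_1(\chi)+\nu m_\chi .
\end{equation}

Apply Proposition~\ref{prop:circle} with $M=F$ and all $\sigma_X=\sigma'_X=1$. We get a triple $t^0=(A^0,B^0,C^0)$ with the chosen local conditions on $\Sigma$. It has a set $\Pi$ of six further primes, all split completely in $F$. Let $\Pi'\subset\Pi$ be the four that divide $A^0C^0$. From now on $b,b',z$ refer to $t^0$. By Lemma~\ref{lem:last} and \eqref{eq:GW}, this curve has
\[
\dim\Sel_\rho-\dim\Sel_\rho^\perp=\delta:=h^0(K,N)-h^0(K,N^\vee)+e(\rho).
\]

\subsection{Classes that cannot be removed}
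Put $F^+=F(\sqrt b,\sqrt z)$ and $F^-=F(\sqrt{b'})$. Let $\Phi\subset H^1(K,N)$ consist of the classes that become trivial over $F^+$ and lie in $\cL_v$ for all $v\in\Sigma$. Let $\Phi^*\subset H^1(K,N^\vee)$ consist of those that become trivial over $F^-$ and lie in $\cL_v^\perp$ for all $v\in\Sigma$. Define integers $d,d^*$ by the following table.
\[
\begin{array}{l|cc}
\rho&d&d^*\\\hline
\mathbf 1&2&2-e(\mathbf1)\\
\text{first kind, non-trivial}&h^0(K,N)&h^0(K,N^\vee)\\
\text{second kind, of order }4&2&0\\
\text{second kind, of $2$-power order}\ge8&1&1\\
\text{second kind, of any other order}&0&0
\end{array}
\]

\begin{lemma}\label{lem:forced}
We have $\dim\Phi\le d$ and $\dim\Phi^*\le d^*$.
\end{lemma}

\begin{proof}
Ramification at $\Pi$ shows that $\Gal(F^+/K)=G\times(\Z/2)^2$. So a class in $\Phi$ has the form $c_0+b\cup x+z\cup x'$, with $c_0\in H^1(G,N)$ and $x,x'\in N^G$. Likewise a class in $\Phi^*$ has the form $c_0+b'\cup x$.

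Let $\rho$ be of the first kind. At an $A$-prime, $z$ equals $b$ up to squares. Lemma~\ref{lem:A} then shows that the unramified class $c_0$ is locally trivial there. Every $g$ is the Frobenius of an $A$-prime, so $c_0=0$ by Lemma~\ref{lem:rep}(a). This proves the bound for $\Phi^*$, and for $\Phi$ when $\rho=\mathbf1$. At a $C$-prime of sign $-$, the class $b$ is trivial, while $z$ is unramified and non-trivial. So $x'$ vanishes in every $W_g^-$. If $\rho\ne\mathbf1$, Lemma~\ref{lem:rep}(b) gives $x'=0$.

Let $\rho=\chi$ be of the second kind. If its order is not a power of $2$, an abelian group acts on $N$ by a non-trivial character, and all these classes vanish. Otherwise $N=k$. The $A$-primes with $\chi(g)=\pm1$ force $c_0$ to be a multiple of the quadratic power of $\chi$, for both $\Phi$ and $\Phi^*$.

For $\Phi$, a $C$-prime of sign $-$ with $\chi(g)=-1$ gives $x'=0$. If $\chi$ has order at least $8$, Lemma~\ref{lem:A}(b) also gives $x=0$. For $\Phi^*$, Lemma~\ref{lem:A}(c) gives $x=0$ and $c_0(g)=0$ whenever $\chi(g)=\pm i$. If $\chi$ has order $4$, this forces $c_0=0$.
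\end{proof}

Put $y=\delta+d^*-d$. It is zero for the first kind. For the second kind, \eqref{eq:echi} shows that $y=\nu m_\chi+O(1)$ as $\nu$ grows. It depends only on $\ker\chi$, and it is even if $\chi$ has $2$-power order.

Let $\chi$ be of the second kind. Using the basis $u,b$ at each place, identify
\[
\bigoplus_{v\in\Sigma_\chi}H^1(K_v,N)=k\otimes(\F_2^2)^{\Sigma_\chi},
\]
and give this space the dot product. Choose a non-degenerate subspace $Y^0\subset(\F_2^2)^{\Sigma_\chi}$ of dimension $y$, depending only on $\ker\chi$. If $\chi$ has $2$-power order, we require in addition that the components of each vector of $Y^0$ sum to zero over each $\Sigma_g$.

This is possible for large $\nu$. The whole space has an orthonormal basis of size $2\nu m_\chi$. The extra requirement defines a subspace of codimension $2m_\chi$, on which the form has rank at least $2\nu m_\chi-4m_\chi\geq y$. A symmetric form over $\F_2$ has non-degenerate subspaces of every even dimension up to its rank.

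\subsection{Auxiliary primes}
The conditions in Lemma~\ref{lem:BC} depend only on the Frobenius and the sign. So we may declare a prime to be a $B$-prime or a $C$-prime before we have a curve for which this is true.

Let $\cQ$ be a set of such primes outside $\Sigma\cup\Pi$. Let $\cH(\cQ)\subset H^1(K,N)$ be the Selmer group with the conditions $\cL_v$ on $\Sigma\cup\cQ$, no condition on $\Pi$, and the unramified condition elsewhere. Let $\cH_0(\cQ)$ be the subgroup of classes unramified on $\Pi$. Let $\cH_{00}(\cQ)\subset\cH_0(\cQ)$ be the subgroup of classes that are also trivial on $\Pi'$.

\begin{proposition}\label{prop:aux}
There is a finite set $\cQ$ of $B$-primes and $C$-primes such that the following hold for all $\rho\in\cI$.
\begin{enumerate}[\textup{(}1\textup{)}]
\item The class $b'$ is a square at each $B$-prime of $\cQ$. At each $C$-prime of $\cQ$, the class $b$ is a square and the residue symbol of $z$ is the sign.
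\item $\sum_{v\in\cQ}e_v=0$.
\item $\dim\cH(\cQ)-\dim\cH_0(\cQ)+\dim\cH_{00}(\cQ)\le d+y$.
\item If $\rho=\chi$ is of the second kind, then $\cH_{00}(\cQ)$ has a subspace $Y_\chi$ that maps isomorphically to $k\otimes Y^0$ under localization at $\Sigma_\chi$. Its classes are trivial on $\Pi$, and at every place of $\Sigma\setminus\Sigma_\chi$ other than the $q_g$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Primes that split completely.} A class that is non-trivial over $F^+$ is locally non-trivial at infinitely many primes that split completely in $F^+$. We can therefore choose $C$-primes $r_1,\dots,r_m$ of sign $+$, split completely in $F^+$, such that
\[
\cH(\{r_1,\dots,r_m\})=\Phi\quad\text{for all }\rho .
\]
Let $\cD\subset H^1(K,N^\vee)$ be the finite group of classes unramified outside $\Sigma\cup\Pi\cup\{r_1,\dots,r_m\}$. In the same way, choose $B$-primes $q_1,\dots,q_a$, split completely in $F^-$, with $a'=a-m\geq0$. We require, for all $\rho$, that any class of $\cD$ trivial at every $q_j$ become trivial over $F^-$.

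Let $\cH\supset\cH_0\supset\cH_{00}$ be the three groups for these $m+a$ primes. The residues at the $q_j$ define a map $\res\colon\cH\to N^a$ with kernel $\Phi$.

The dual Selmer groups of $\cH,\cH_0,\cH_{00}$ form an increasing chain inside $\Phi^*$. Let $x_1\le x_2\le x_3\le d^*$ be their dimensions. Formula \eqref{eq:GW} gives
\begin{align*}
\dim\cH&=\delta+(a'+4)n+x_1,\\
\dim\cH_0&=\delta+(a'-2)n+x_2,\\
\dim\cH_{00}&=\delta+(a'-6)n+x_3 .
\end{align*}
So a complement $Y_1$ to $\cH_{00}$ in $\cH_0$ satisfies
\begin{equation}\label{eq:count}
\dim\cH-a'n-\dim Y_1\le\delta+d^*=d+y .
\end{equation}

For the first kind put $Y_2=0$. For the second kind, we lift $k\otimes Y^0$ to a subspace $Y_2\subset\cH_{00}$ of dimension $y$. We require its classes to be trivial on $\Sigma\setminus\Sigma_\chi$, on $\Pi$ and at the $r_j$. By global duality, such a lift exists if $k\otimes Y^0$ is orthogonal to the classes of $\cD$ that are trivial at all $q_j$. These classes vanish unless $\chi$ has $2$-power order. In that case they have the form $c_0+xb'$. Such a class pairs with $x_1u+x_2b$ at a place of $\Sigma_g$ to give $x_1x+x_2c_0(g)$. Orthogonality follows, because the components sum to zero over each $\Sigma_g$.

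Choose $Y\subset\cH$ of minimal dimension among the subspaces that contain $\Phi+Y_1+Y_2$ and have codimension at most $a'n$. By \eqref{eq:count} and Lemma~\ref{lem:forced},
\begin{equation}\label{eq:Y}
\dim Y-\dim Y_1\le d+y .
\end{equation}
There is a linear map $Z_\rho\colon N^a\to N^{a'}$ with $Y=\ker(Z_\rho\circ\res)$. By Proposition~\ref{prop:circuit}, all the $Z_\rho$ are the value of one circuit $(g_1,\dots,g_l;X)$. We now realize this circuit by primes.

\emph{The columns.} For $1\le j\le l$, consider the compositum of $F^-$ and the fields cut out by those classes of $\cD$, for all $\rho$, that are unramified at $q_{g_j}$. It is unramified at $q_{g_j}$. Choose a $B$-prime $q'_j$ with the same Frobenius as $q_{g_j}$ in this field. In particular $b'$ is a square at $q'_j$.

A class of $\cD$ that lies in $\cL^\perp_v$ at $v=q_{g_j}$ is unramified there, and its value at Frobenius annihilates $U_{g_j}$. The same then holds at $q_j'$. By global duality, each $x\in U_{g_j}$ is the residue at $q'_j$ of a class that
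\begin{itemize}
\item lies in $\cL_v$ at $v=q_{g_j}$;
\item is trivial at all other places of $\Sigma\cup\Pi\cup\{r_1,\dots,r_m\}$;
\item is unramified everywhere else, apart from $q_j'$.
\end{itemize}
Choose these classes linearly, and write $c_x$ for the class attached to $x\in\bigoplus_jU_{g_j}$. Adding the $q'_j$ enlarges $\cH$ to
\[
\cH'=\cH\oplus\Bigl\{c_x:x\in\bigoplus\nolimits_jU_{g_j}\Bigr\}.
\]

\emph{The rows.} Let $M'$ be the compositum of $F^+$ and the fields cut out by all classes of $\cH'$, for all $\rho$. It is unramified at each $r_g$. Let $\gamma_g\in\Gal(M'/K)$ be the Frobenius there. By the local condition at $r_g$, the value $c(\gamma_g)$ vanishes in $W_g$ for all $c\in\cH'$.

Let $q$ run over the $a+l$ primes $q_j$ and $q'_j$. Their inertia generators $\tau_q$ lie in $\Gal(M'/F^+)$, on which each $c\in\cH'$ is an equivariant homomorphism. Given $\alpha_q\in\F_2[G]$, a suitable product $\tau_\alpha$ of conjugates of the $\tau_q$ therefore satisfies
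\[
c(\tau_\alpha)=\sum_q\alpha_q\res_qc\quad\text{for all $\rho$ and all }c\in\cH'.
\]
Choose a $C$-prime of sign $\varepsilon(g)$ with Frobenius $\tau_\alpha\gamma_g$ in $M'$. It has the same Frobenius as $r_g$ in $F^+$, so it satisfies (1). It imposes on $\cH'$ exactly the condition that $\sum_q\alpha_q\res_qc$ vanish in $W_g$. We add one such prime for each row $(\alpha_q)$ of $X$. For the first $a'$ rows we take $g=1$, and for the others $g=g_1,\dots,g_l$.

Let $\cQ$ be the set of all primes chosen. Then (1) holds, and (2) follows from Lemma~\ref{lem:BC}. Consider a class $c+c_x\in\cH'$ with $c\in\cH$. The last $l$ rows say that $x=\overline X_{22}^{\,-1}X_{21}\res c$. The first $a'$ rows then say that $Z_\rho\res c=0$. So $c\mapsto c+c_x$ is an isomorphism $Y\to\cH(\cQ)$. It preserves the localizations on $\Pi$, and on $\Sigma$ away from the $q_g$. The image of $Y_1$ lies in $\cH_0(\cQ)$ and meets $\cH_{00}(\cQ)$ trivially, so \eqref{eq:Y} gives (3). The image of $Y_2$ is the space $Y_\chi$ in (4).
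\end{proof}

\subsection{The second curve}
Put $S=\Sigma\cup\cQ$. Let $M$ be the compositum of $F$ and the fields cut out by the classes in $\cH_0(\cQ)$ and in its dual Selmer group, for all $\rho$. It is unramified outside $S$, and $\Gal(M/F)$ is killed by $2$.

On $\Sigma$ take $t_v=t^0$. At the primes of $\cQ$, take
\[
t_v=\bigl(A^0,\ B^0\pi^{4|G|},\ A^0-B^0\pi^{4|G|}\bigr)\quad\text{or}\quad t_v=\bigl(A^0,\ A^0-C^0\pi^{4|G|},\ C^0\pi^{4|G|}\bigr),
\]
for $B$-primes and $C$-primes respectively. By Proposition~\ref{prop:aux}(1), the signs are the declared ones. Moreover, each $X_v/X^0$ is the square of a unit times a power of $\pi^{4|G|}$. Such an element has trivial image in $\Gal(M/K)^{\rm ab}$, because inertia at $v$ has order at most $2$ and the exponent of $\Gal(M/K)$ divides $2|G|$.

The reciprocity law for $A^0,B^0,C^0$ now shows that \eqref{eq:rec} holds, with the Frobenius elements of the six primes of $\Pi$ as the $\sigma_X,\sigma'_X$. Proposition~\ref{prop:circle} gives a triple $t$ with the prescribed local conditions on $S$. Its six primes outside $S$ form a set $\Pi_t$ disjoint from $\Pi$, and they have the same Frobenius elements in $M$ as those of $\Pi$. From now on $E=E_t$.

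\begin{lemma}\label{lem:final}
For every $\rho\in\cI$ we have $\dim I_\rho\le d$ and $\dim\Sel_\rho^\perp\le d^*$.
\end{lemma}

\begin{proof}
Let $\cH_t$ be defined as $\cH(\cQ)$ was, with $\Pi_t$ in place of $\Pi$. It contains both $\Sel_\rho$ and $\cH_0(\cQ)$. By global duality, the codimension of $\cH_0(\cQ)$ in $\cH_t$ is determined by the values of its dual Selmer group at the Frobenius elements of $\Pi_t$. These agree with the values at $\Pi$. Hence $\dim\cH_t=\dim\cH(\cQ)$.

By Lemma~\ref{lem:last}, a class of $\cH_0(\cQ)$ lies in $\Sel_\rho$ if and only if it is trivial at the four primes of $\Pi_t$ dividing $AC$. These have the same Frobenius elements as the primes of $\Pi'$. So $\Sel_\rho\cap\cH_0(\cQ)=\cH_{00}(\cQ)$, and Proposition~\ref{prop:aux}(3) gives
\[
\dim\Sel_\rho\le d+y .
\]
By \eqref{eq:GW} and Proposition~\ref{prop:aux}(2), we still have $\dim\Sel_\rho-\dim\Sel_\rho^\perp=\delta$. Hence $\dim\Sel_\rho^\perp\le d^*$. For the first kind $y=0$, and we are done.

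Let $\rho=\chi$ be of the second kind. We remove the $y$ extra dimensions by a pairing of Cassels--Tate type. Take $c_1\in I_\chi$. It is the first component of the reduction $c_1f_1+c_2f_2$ of a class in $H^1_f(K,\bT)$. Take also $c'\in Y_{\chi^{-1}}$.

At each place $v$, lift $c'$ to a class of $H^1_f(K_v,\bT)$ for $\chi^{-1}$, with reduction $c'f_1+c''_vf_2$. We may take $c''_v=0$ for $v\notin\Sigma_\chi$. Indeed, at such a place one of three things holds: $c'$ is locally trivial; or $v$ is a $B$-prime or $C$-prime, and Lemma~\ref{lem:BC} applies; or everything is unramified. Here we use that $c'$ is trivial on $\Pi$, and hence on $\Pi_t$.

Local orthogonality gives $\langle c_1,c''_v\rangle_v+\langle c_2,c'\rangle_v=0$ for all $v$. The second terms have sum zero, by global reciprocity. Therefore
\[
\sum_{v\in\Sigma_\chi}\langle c_1,c''_v\rangle_v=0 .
\]
At $v\in\Sigma_\chi$ write $c_1=x_1u+x_2b$ and $c'=x_1'u+x_2'b$. By Lemma~\ref{lem:A}(c), $c''_v=x_2'u+x_1'b'$, so the local term is $x_1x_1'+x_2x_2'$. Thus the localization of $c_1$ at $\Sigma_\chi$ is orthogonal to $k\otimes Y^0$. Since $Y^0$ is non-degenerate, $I_\chi\cap Y_\chi=0$. Both spaces lie in $\Sel_\chi$, so $\dim I_\chi\le d$.
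\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $\rho\ne\mathbf1$, the table gives $d(\rho)+d^*(\rho^\vee)=2h^0(K,N)$. By Lemmas~\ref{lem:rank} and~\ref{lem:final}, no non-trivial member of $\cI$ occurs in $E(F)\otimes\overline\Q_2$. The members of $\cI$ are the only irreducible representations with non-zero $\Gal(F/L)$-invariants. Hence $\rank E(L)=\rank E(K)$. For $\rho=\mathbf1$, the same lemmas give $\rank E(K)\le2-e(\mathbf1)$.

The reduction at an $A$-prime has type III, so the $2$-primary torsion of $E(K)$ is generated by $(0,0)$. If $P$ were torsion, its class $-AC$ would equal $1$ or $AB$ up to squares. The primes of $\Pi_t$ dividing $C$ rule this out. So $\rank E(K)\ge1$.

Finally, $j(E)$ has a pole at the primes of $\Pi_t$ dividing $B$. These can be taken of arbitrarily large norm, so infinitely many $j$-invariants occur.
\end{proof}

\section{Hilbert's $10^{\text{th}}$ Problem for rings of integers of $\Q(\sqrt[3]p,\sqrt d)$}\label{sec:app}

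\subsection{Examples of admissible extensions}

\begin{lemma}\label{lem:ex}
The extension $L/K$ is admissible in each of the following cases.
\begin{enumerate}[\textup{(}a\textup{)}]
\item $G_0=J\rtimes H_0$, where $J$ is an elementary abelian $2$-group, possibly trivial, and the squares in $H_0$ generate a subgroup of odd order.
\item $[L:K]$ is an odd prime and $G_0$ is solvable.
\item $[L:K]=n\ge5$ is odd and $G_0$ is $A_n$ or $S_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For solvable groups, condition (iii) of Definition~\ref{def:adm} follows from (ii). Indeed, if $\overline H\ne1$, then a minimal normal subgroup of $\overline H$ has odd order and fixes no non-zero vector. This forces the cohomology to vanish.

(a) Suppose first that $J=1$, and let $H_1$ be the subgroup generated by the squares. The exponent of $H_0$ is not divisible by $4$, which gives (i). An irreducible character of $H_1$ extends to its stabilizer, because $|H_1|$ is prime to the index. Since $H_0/H_1$ is abelian, $\rho|_{H_1}$ is then a multiplicity-free sum of conjugate irreducible representations. These remain irreducible and distinct modulo $2$, which gives (ii).

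In general, $\rho_0$ is the product of a character of $J$ and an irreducible representation of a subgroup of $H_0$. The previous argument applies to that subgroup.

(b) The group $G_0$ has a normal cyclic subgroup of order $[L:K]$. The non-trivial members of $\cI$ are induced from characters of this subgroup, and restrict to it without multiplicity. So (i) and (ii) hold with $J=1$.

(c) The non-trivial member of $\cI$ is rational. Its reduction is the sum-zero submodule $N\subset\F_2^n$, which is absolutely irreducible for odd $n\geq5$. We have $\F_2^n=\F_2\oplus N$. The group $G_0$ and a point stabilizer have equally many quadratic characters. Shapiro's lemma therefore gives $H^1(G_0,N)=0$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thmA}--\ref{thmC}]
Theorem~\ref{thmB} is the abelian case of Theorem~\ref{thm:main}, since a cyclic extension has infinitely many inert primes.

In case (i) of Theorem~\ref{thmC}, the group $G_0$ is a subquotient of a product of copies of $S_3$ and groups of odd order. So Lemma~\ref{lem:ex}(a) applies with $J=1$. Cases (iii) and (iv) follow from (i) in degree at most $3$, and otherwise from Lemma~\ref{lem:ex}(b) and (c). In both cases $G_0$ contains a cycle of full length, so infinitely many primes are inert.

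In case (ii), degrees $2$, $3$ and $5$ are now covered. A quartic extension is either abelian, or has as its group the semidirect product of the Klein four-group with a subgroup of $S_3$. Lemma~\ref{lem:ex}(a) applies to the latter.

The fields of Theorem~\ref{thmA} fall under case (i). If $d\ne-3$, then $G_0=S_3\times\Z/2$, and an element of order $6$ permutes the six embeddings in one cycle.
\end{proof}

\subsection{Application to Hilbert's $10^{\text{th}}$ Problem}
The argument of \cite{KLS} needs a curve over $\Q$ of rank zero over $\Q(\sqrt[3]p)$ and positive rank over the quadratic field. That paper asks for enough such curves to bring the density of $p$ up to one, while keeping a positive density of $q$. If the curve may depend on the field, no pair has to be left out.

\begin{corollary}
Let $p$ be any prime and $d\neq1$ any square-free integer. Infinitely many elliptic curves over $\Q$ have rank zero over $\Q(\sqrt[3]p)$ and positive rank over $\Q(\sqrt d)$.
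\end{corollary}

\begin{proof}
Let $E$ be as in Theorem~\ref{thmA}, and let $E^{(d)}$ be its quadratic twist by $d$. The rank of $E^{(d)}$ over $\Q(\sqrt[3]p)$ is $\rank E(L)-\rank E(\Q(\sqrt[3]p))=0$. Over $\Q(\sqrt d)$ it is isomorphic to $E$, which has positive rank.
\end{proof}

By Theorem~\ref{thm:Shl}, a single elliptic curve over $\Q$ now gives a Diophantine definition of $\Z$ in $\cO_L$, whenever $L/\Q$ is as in Theorems~\ref{thmA}--\ref{thmC}. In particular, Theorems A--D of \cite{KLS} hold for all $p$ and $q$. This undecidability was already known from \cite{KP,ABHS}. What is new is the existence of the curves.

\end{document}
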